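\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{{\rm e}}
\renewcommand{\i}{{\rm i}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Hc}{H_{\rm cl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Wr}{\mathcal W_{\rm rad}}
\newcommand{\p}{\mathsf p}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title[Wannier's threshold law]{Quantum three-body scattering at low energies: Wannier's threshold law}
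\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two electrons and a fixed nucleus of charge $Z\geq1$ in three dimensions, with the exact Coulomb interactions, at energies $E$ just above the threshold of complete break-up. We prove the law predicted by Wannier in 1953. For every rapidly decaying source the cross section for double ionization equals $(c+o(1))E^{\zeta}$ as $E\searrow0$, where
$\zeta=\frac14\big(\sqrt{(100Z-9)/(4Z-1)}-1\big)$,
and $c>0$ for all sources outside a proper closed subspace. In the limit the electrons leave in opposite directions, and the energy is shared according to a law that does not depend on the source.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

For two particles with an attractive Coulomb force, or a similar slowly decaying force, the low-energy regime is well understood. The resolvent has a limit at zero energy \cite{FS}; see \cite{IT} for recent work. Derezi\'nski and Skibsted \cite{DS} showed that the wave and scattering matrices have limits too, and that these are governed by the classical orbits of zero energy.

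For three charged particles the corresponding question concerns the threshold at which all three can separate. Wannier \cite{Wa} argued from classical mechanics that the break-up cross section vanishes there like a non-integer power of the energy, the exponent being determined by the instability of one zero-energy orbit. In this paper we derive this law from the Schr\"odinger equation.

\subsection{The cross section for double ionization}

Let $x=(x_1,x_2)\in\R^6$, $r_j=|x_j|$, $r_{12}=|x_1-x_2|$ and $p=-\i\nabla$. For a real number $Z\geq1$ we consider
\begin{equation}
H=T+V,\qquad T=\tfrac12p^2,\qquad V=-\frac Z{r_1}-\frac Z{r_2}+\frac1{r_{12}},
\end{equation}
on $L^2(\R^6)$, with domain $H^2(\R^6)$. Asymptotic completeness holds \cite{En,De}: the Dollard wave operators of all channels exist, and their ranges span the continuous subspace. In the two-cluster channels one electron stays bound to the nucleus. Let $\Pi$ be the projection onto the range of the outgoing wave operator of the remaining, free channel. On $\Ran\Pi$ the asymptotic velocity $v^+=(v_1^+,v_2^+)$ obeys $|v^+|^2=2H$. We write $\hat v^+=v^+/|v^+|$.

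Let $L^{2,s}=\langle x\rangle^{-s}L^2(\R^6)$ and $L^{2,\infty}=\bigcap_sL^{2,s}$. For $f\in L^{2,\infty}$ we define
\begin{equation}
\sigma_f(E)=\frac{\d}{\d E}\,\|1(H\leq E)\,\Pi f\|^2,\qquad E>0 .
\end{equation}
If $f$ is a component of $(x_1+x_2)\psi_0$, where $\psi_0$ is the ground state, then $\sigma_f$ is, up to a smooth positive factor, the total cross section for double photoionization in the dipole approximation. The function $\sigma_f$ is defined almost everywhere, and limits $E\searrow0$ are taken outside a null set. (Continuity at positive energies is studied in \cite{Sk}. We do not need it.)

\subsection{Wannier's law}

Put
\begin{equation}\label{eq:zeta}
\zeta=\frac14\Big(\sqrt{\frac{100Z-9}{4Z-1}}-1\Big).
\end{equation}
Thus $\zeta\approx1.127$ for $Z=1$, and $\zeta\approx1.056$ for helium. Our main result is the following.

\begin{thm}\label{thm:main}
There is a continuous non-negative quadratic form $c$ on $L^{2,\infty}$, which is not identically zero, such that for all $f\in L^{2,\infty}$
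\[
\sigma_f(E)=\big(c(f)+o(1)\big)E^{\zeta}\quad\text{as }E\searrow0 .
\]
\end{thm}

In particular $c(f)>0$ on an open dense set, so the exponent is exact.

\subsection{Distribution of the outgoing velocities}

In Section \ref{sec:cl} we describe a family of collinear classical orbits of energy $1$ that start at triple collision. They carry a natural label $\tau\in\R$. Both electrons escape with positive speeds $v_1(\tau),v_2(\tau)$ when $\tau$ lies in an interval $]-\tau_*,\tau_*[$. Let $\hat v(\tau)=2^{-1/2}(v_1(\tau)\omega,-v_2(\tau)\omega)$, where $\omega\in S^2$ is arbitrary.

\begin{thm}\label{thm:share}
Let $F\in C(S^5)$ be invariant under simultaneous rotations of the two electrons. Then for all $f\in L^{2,\infty}$
\[
\lim_{E\searrow0}E^{-\zeta}\frac{\d}{\d E}\big\langle f,1(H\leq E)F(\hat v^+)\Pi f\big\rangle
=\frac{c(f)}{2\tau_*}\int_{-\tau_*}^{\tau_*}F(\hat v(\tau))\,\d\tau .
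\]
\end{thm}

\begin{remark*}
We do not decide whether $c(f)>0$ for a prescribed source, such as the dipole source above. Nor do we treat an incoming plane wave, which would be needed for ionization by electron impact.
\end{remark*}

\subsection{Earlier work}

In the physics literature Wannier's exponent has been rederived by WKB and other semiclassical approximations \cite{Pe,Ra,Ro}, and it has been observed in the photoionization of helium \cite{KSA}. We are not aware of a previous proof. The closest rigorous work on many-body Coulomb thresholds is that of Skibsted and Wang \cite{SW}. It treats two-cluster thresholds and excludes the one considered here.

After multiplication by $|x|$ the zero-energy equation resembles a Schr\"odinger equation with a potential homogeneous of degree zero. For smooth potentials of that kind, Herbst and Skibsted \cite{HS} proved that no quantum states follow unstable classical channels, and Hassell, Melrose and Vasy \cite{HMV} described the solutions near non-degenerate critical points. Our problem is to find the exact rate at which such a channel empties, uniformly in a second small parameter, with a singular potential and a sphere of critical points.

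Several of our tools are borrowed. The reduced classical equations are McGehee's \cite{Mc}. Our wave front set is a version of the zero-energy wave front set of \cite{DS}. Section \ref{sec:res} uses complex dilations \cite{BC}. The idea of playing a quantized stable coordinate against the uncertainty principle appears in \cite{HS} and, in a form close to ours, in \cite{Dy}.

\subsection{Organization of the paper}

Section \ref{sec:not} fixes the notation. In Section \ref{sec:cl} we study Wannier's orbit and its unstable manifold $\cU$. In Section \ref{sec:res} we construct $u=(H-E-\i0)^{-1}f$ down to $E=0$.

In Section \ref{sec:wf} we show that, for large $|x|$, the function $u$ lives on $\cU$ and in two regions from which double escape is impossible. Section \ref{sec:flux} is the core of the paper. There we prove that the flux of $u$ along $\cU$ is asymptotically a constant times $E^\zeta\d\tau$.

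In Section \ref{sec:ch} we determine the channel into which each part of this flux goes. The theorems are proved in Section \ref{sec:end}.

\section{Notation and conventions}\label{sec:not}

We put $r=|x|$, $\hat x=x/r$, $R(z)=(H-z)^{-1}$ and $A=\frac12(x\cdot p+p\cdot x)=A_1+A_2$. The classical Hamiltonian is $\Hc=\frac12\xi^2+V$, and $\p_j=x_j\cdot\xi_j/r_j$ are the radial momenta. A \emph{collision} is a point with $r_1r_2r_{12}=0$. The Poisson bracket is normalized by $\{\xi,x\}=1$.

For $\rho\geq1$ the substitution $x\to\rho x$ transforms $H-E$ into
\begin{equation}\label{eq:scale}
\rho^{-1}(H_h-E\rho),\qquad H_h=\tfrac12h^2p^2+V,\qquad h=\rho^{-1/2}.
\end{equation}
We write $\Op$ and $\Op_h$ for the Weyl and the semiclassical Weyl quantization. Away from collisions we use the standard semiclassical calculus \cite{Zw}: ellipticity, the sharp G\aa rding inequality, Egorov's theorem and propagation of wave front sets over bounded times.

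We often obtain an inequality
\[
N(a)\leq Ch^{\delta}N(\tilde a)+M+O(h^\infty),\qquad\delta>0 .
\]
Here $N(a)$ is a squared norm localized by a cutoff $a$, the cutoff $\tilde a$ is slightly larger, and $N$ is a priori bounded by a power of $h^{-1}$. Using it for finitely many nested cutoffs gives $N(a)\leq CM+O(h^\infty)$. We call this \emph{iteration}.

\section{Classical orbits}\label{sec:cl}

\subsection{Reduced equations}

The equations of motion are invariant under $(x,\xi,t)\to(\rho x,\rho^{-1/2}\xi,\rho^{3/2}t)$. On the quotient, with collisions removed, we use the variables
\[
\hat x,\qquad \nu=r^{-1/2}x\cdot\xi,\qquad\eta=r^{1/2}\xi-\nu\hat x,\qquad
e=r\Hc=\tfrac12(\nu^2+\eta^2)+V(\hat x).
\]
We identify subsets of the quotient with scale invariant subsets of phase space. With a prime denoting $r^{3/2}\d/\d t$, we have
\begin{equation}\label{eq:red}
(\ln r)'=\nu,\quad\hat x'=\eta,\quad e'=\nu e,\quad\nu'=e+\tfrac12\eta^2,\quad(\nu^2-2e)'=\nu\eta^2 .
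\end{equation}

If $\eta=0$ on a time interval, then $\nabla V=\mu x$ for some real $\mu$. This forces $x_1$ and $x_2$ to be parallel. If they point in the same direction and $r_1>r_2$, then
$\mu r_1=Zr_1^{-2}-r_{12}^{-2}<Zr_2^{-2}+r_{12}^{-2}=\mu r_2$,
which is impossible since the right side is positive. If they are opposite, then $\mu r_j=Zr_j^{-2}-r_{12}^{-2}>0$, and subtraction gives $r_1=r_2$. Hence
\begin{equation}\label{eq:cc}
\eta\equiv0\quad\Longrightarrow\quad x_1=-x_2\ \text{ and }\ \nu^2-2e=k_*:=\sqrt2\,(4Z-1).
\end{equation}
The outgoing rest points therefore form the two-sphere
\[
\cC=\{x_1=-x_2,\ \eta=0,\ \nu=\nu_*\},\qquad\nu_*=\sqrt{k_*},
\]
parametrized by $\omega=x_1/r_1$. Near $\cC$ we use $\ln r$ as time and denote the derivative along the flow by $D$. Thus $Dr=r$ and $De=e$.

\subsection{The unstable manifold}

A point of $\cC$ represents the orbit $x_1=-x_2=r_1\omega$ with $r_1^3=\frac92(Z-\frac14)t^2$. Its variational equation splits into equations $\ddot y=-\frac29\kappa t^{-2}y$. For each of them $y/r$ behaves like $r^a$ with $a=-\frac14\pm\frac14\sqrt{9-8\kappa}$:
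\[
\begin{array}{l|c|l}
\text{displacement}&\kappa&a\\ \hline
\delta x_1=-\delta x_2\parallel\omega&-2&1,\ -\frac32\\
\delta x_1=\delta x_2\parallel\omega&-8Z/(4Z-1)&\zeta,\ -\zeta-\frac12\\
\delta x_1=-\delta x_2\perp\omega&1&0,\ -\frac12\\
\delta x_1=\delta x_2\perp\omega&4Z/(4Z-1)&\Re a<0
\end{array}
\]
The exponent $-\frac32$ belongs to time translation and disappears in the quotient. The exponent $0$ belongs to the tangent space of $\cC$. So $\cC$ is normally hyperbolic, with two unstable directions. Its unstable manifold $\cU$ is smooth and four-dimensional, and consists of collinear orbits. We continue these up to their first collision, if there is one. Near $\cC$ the symbol $\cU$ refers to the local unstable manifold.

Let $J=r^{-1/2}(\ell_1+\ell_2)$, where $\ell_j=x_j\times\xi_j$. Then $DJ=-J/2$.

\begin{lemma}\label{lem:coord}
Near $\cC$ there are smooth rotation invariant functions $\phi,q,s$ with the following properties.
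\begin{enumerate}[\normalfont(i)]
\item $\phi$ is comparable to the squared distance to $\cU$, and $D\phi\leq-2\beta_0\phi$ for some $\beta_0>0$.
\item $q$ and $s$ are odd under exchange of the electrons. On $\cU$ we have $s=0$ and $J=0$, and $(\omega,e,q)$ are coordinates.
\item Each of $Dq-\zeta q$ and $Ds+(\zeta+\frac12)s$ has the form $m_1q+m_2s+m_3\cdot J$ with smooth coefficients, where $m_1=0$ on $\cU$ and $m_2=0$, $m_3=0$ on $\cC$.
\item $r^{1/2}\{s,q\}=1$ on $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the squared distance in a metric adapted to the contracting flow on the normal bundle of $\cU$ over $\cC$.

Put $q_0=(r_1-r_2)/r$ and $p_0=r^{1/2}(\p_1-\p_2)$, and let $\vartheta$ be the angle between $x_1$ and $x_2$. Then
\[
\dot\p_1-\dot\p_2=\frac{\ell_1^2}{r_1^3}-\frac{\ell_2^2}{r_2^3}-\frac Z{r_1^2}+\frac Z{r_2^2}+\frac{(r_1-r_2)(1+\cos\vartheta)}{r_{12}^3}.
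\]
Since $\ell_1^2-\ell_2^2=(\ell_1+\ell_2)\cdot(\ell_1-\ell_2)$, we get $D(q_0,p_0)=M(q_0,p_0)+M'J$ with smooth matrices. On $\cC$ we have $M'=0$, and $M$ is constant with eigenvalues $\zeta$ and $-\zeta-\frac12$. Let $q_1,s_1$ be corresponding linear combinations of $q_0,p_0$, such that $q_1$ and $q_0$ have the same sign on $\cU$.

By the exchange symmetry, $s_1=q_1\varphi(q_1,e)$ and $Dq_1=(\zeta+\psi(q_1,e))q_1$ on $\cU$. Here $\varphi$ and $\psi$ are smooth, even in $q_1$, and vanish at the origin. Let $g(q_1,e)$ be the integral of $\psi$ over the backward orbit in $\cU$. It is smooth, because the backward flow and its derivatives in $(q_1,e)$ decay exponentially. Put $q=\e^{-g}q_1$ and $s=s_1-q_1\varphi(q_1,e)$. On $\cU$ we then have $s=0$ and $Dq=\zeta q$, and (ii), (iii) follow. Finally $r^{1/2}\{p_0,q_0\}=2$ on $\cC$, so (iv) holds after multiplying $s$ by a constant.
\end{proof}

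\subsection{Single and double escape}

The function $\tau=e^{-\zeta}q$ is constant on each orbit in $\cU$ of positive energy. We use it as a label and normalize the energy to be $1$.

\begin{lemma}\label{lem:orb}
There is $\tau_*\in\,]0,\infty[$ such that the orbits with $|\tau|<\tau_*$ have no collision and have asymptotic speeds $v_1(\tau),v_2(\tau)>0$, while those with $|\tau|>\tau_*$ end in a collision of one electron with the nucleus.
\end{lemma}

\begin{proof}
The equations are $\ddot r_j=-Zr_j^{-2}+(r_1+r_2)^{-2}$. Since $Z\geq1$, the right side is negative, increasing in $r_j$, and decreasing in the other radius. In particular, on an orbit without collision both $\dot r_j$ are positive and decrease to limits $v_j\geq0$, and $r_j\to\infty$.

Let all orbits start at $t=0$. For small $t$ we have $r_1-r_2=(C\tau+o(1))t^{2(1+\zeta)/3}$ with $C>0$, and this may be differentiated. By conservation of energy, $r_1+r_2$ and its derivative differ from their values for $\tau=0$ by a relative error $O(q^2)$. So, when two labels are compared, the larger one has the larger values of $r_1,\dot r_1,-r_2,-\dot r_2$ for small $t$. By the monotonicity of the forces these four differences increase as long as both orbits exist.

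It follows that the labels of the collision-free orbits form a symmetric interval, on which $v_2$ is strictly decreasing and $v_1$ is strictly increasing. Hence $v_1,v_2>0$ in its interior. The interior contains $0$, since $v_1(0)=v_2(0)=1$ and escape with positive speeds is stable under perturbation.

On an orbit in $\cU$ with $e=0$ and $q>0$, the difference $\dot r_1-\dot r_2$ is positive and increasing. Without a collision the energy would thus be positive. So $\dot r_2<0$ at some time. By continuity in the reduced space the same holds for all large $\tau$, and the interval is bounded.
\end{proof}

Fix a number $\gamma$ with $4Z-1<\gamma<k_*$. For $r_1=r_2$ we have $-2r_1V\leq4Z-1$. So we can fix $c_1<1$ such that
\begin{equation}\label{eq:barrier}
-2r_1V<\gamma\quad\text{for }c_1r_1\leq r_2\leq r_1 .
\end{equation}
Within $\{\Hc\geq0\}$ define
\[
\cS_1=\big\{r_2<r_1,\ \p_1>(2\Hc+\gamma/r_1)^{1/2}\big\}.
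\]
Define $\cS_2$ by exchanging the electrons, and put $\cS=\cS_1\cup\cS_2$.

\begin{lemma}\label{lem:S}
The set $\cS$ is invariant under the forward flow. Every orbit in $\cU$ with $|\tau|>\tau_*$ enters $\cS$ before its collision.
\end{lemma}

\begin{proof}
Since $\p_1^2\leq2\Hc-2V$, \eqref{eq:barrier} gives $r_2<c_1r_1$ on $\cS_1$. For $r_2<r_1$ the repulsion pushes the first electron outwards, so $\dot\p_1\geq-Zr_1^{-2}$. On $\cS_1$ the time derivative of $(2\Hc+\gamma/r_1)^{1/2}$ is at most $-\frac\gamma2r_1^{-2}<-Zr_1^{-2}$. This proves the invariance.

By \eqref{eq:red}, $\nu\geq(k_*+2e)^{1/2}$ on the orbits of $\cU$ of positive energy. As $r_2\to0$ we have $r_2\p_2\to0$, so in the limit $\p_1\geq(2\Hc+k_*/r_1)^{1/2}$. Since $\gamma<k_*$, the orbit has entered $\cS_1$.
\end{proof}

\section{Boundary values of the resolvent}\label{sec:res}

Let $m(t)=1+t$ for $t\geq0$ and $m(t)=\e^t$ for $t<0$.

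\begin{prop}\label{prop:res}
For $\Re z\geq0$, $\Im z>0$ and $a,b\in\R$,
\begin{subequations}
\begin{align}
\|1(A\leq a)\,r^{-1}R(z)r^{-1}\,1(A\geq b)\|&\leq Cm(a-b),\label{eq:A1}\\
|z|\,\|1(A\leq a)\,R(z)\,1(A\geq b)\|&\leq Cm(a-b).\label{eq:A2}
\end{align}
\end{subequations}
For $f\in L^{2,3}$ and $0\leq E\leq1$ the limit $u=R(E+\i0)f$ exists in $L^{2,-4}$, is continuous in $E$, and obeys $\|\langle x\rangle^{-3}u\|_{H^2}\leq C\|\langle x\rangle^3f\|$.
\end{prop}

\begin{proof}
For $0<\theta\leq1$ let $B=\e^{-\i\theta}T+V-\e^{\i\theta}z$. Then $-\Im B\geq c\theta(T+|z|)$. Hence $B$ is invertible, and by Hardy's inequality
\[
\|r^{-1}B^{-1}r^{-1}\|+|z|\,\|B^{-1}\|\leq C/\theta .
\]
Analytic continuation from real dilations gives $\e^{-\theta A}R(z)\e^{\theta A}=\e^{\i\theta}B^{-1}$, while $r^{-1}$ only acquires a phase. So the left sides of \eqref{eq:A1} and \eqref{eq:A2} are at most $C\theta^{-1}\e^{\theta(a-b)}$. We optimize in $\theta$.

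By a dyadic decomposition in $A$, the operator $\langle A\rangle^{-2}r^{-1}R(z)r^{-1}\langle A\rangle^{-2}$ is uniformly bounded. The operators $\langle A\rangle^2rR(\pm\i)\langle x\rangle^{-3}$ are bounded, and
\[
R(z)=R(\i)+(z-\i)R(\i)^2+(z-\i)^2R(\i)R(z)R(\i).
\]
This gives the weighted bound for bounded $z$, and the equation upgrades it to $H^2$.

For fixed $\theta$ the operator $B^{-1}$ is holomorphic in $z$ across $]0,\infty[$. As $z\to0$, the functions $B^{-1}r^{-1}g$ with $g\in L^2$ are bounded in $\dot H^1$. Each weak limit point solves $(\e^{-\i\theta}T+V)w=r^{-1}g$. This equation has at most one solution in $\dot H^1$. Indeed, pair the homogeneous equation with $\chi(x/\rho)w$, take the imaginary part and let $\rho\to\infty$. By Hardy's inequality we obtain $\nabla w=0$. Thus $R(z)f$ is weakly continuous up to $[0,1]$. Local compactness gives continuity in $L^{2,-4}$.
\end{proof}

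\section{Wave front set of outgoing solutions}\label{sec:wf}

\subsection{Definitions}

We consider families of functions $u$, each attached to an energy $E\in[0,1]$ and a radius $\rho_*\geq1$. Put $u_\rho(x)=u(\rho x)$ and $h=\rho^{-1/2}$. A quantity is \emph{negligible} if it is $O(\rho^{-\infty})$ uniformly in the family, as long as $E\rho$ and $\rho_*/\rho$ stay bounded. For functions this refers to the $L^2$-norm on compact subsets of $\R^6\setminus\{0\}$.

A point of the reduced phase space does not belong to $\cW$ if $\Op_h(a)u_\rho$ is negligible for some $a\in C_c^\infty$ that is non-zero at a representative of the point.

The set $\cW$ contains no information at collisions. We therefore also use \emph{radial operators}. These are $h$-pseudodifferential operators in $r$ alone, acting on $L^2(S^5)$-valued functions. Their symbols are functions of $(r,\nu)$. A point $(\nu_0,e_0)\in\R\times[0,\infty[$ does not belong to $\Wr$ if some radial operator, elliptic at $(1,\nu_0)$, makes $u_\rho$ negligible for $E\rho$ near $e_0$. Both sets are closed, and $(\nu,e)$ maps $\cW$ into $\Wr$.

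\begin{cond}\label{cond:out}
Uniformly in the family:
\begin{enumerate}[\normalfont(1)]
\item $\|\langle x\rangle^{-3}u\|_{H^2}\leq C\rho_*^{\,C}$.
\item Every radial operator of order zero, with symbol supported in a set $\{r\in K,\ \nu\leq-\delta\}$ where $K\subset\,]0,\infty[$ is compact and $\delta>0$, makes $u_\rho$ negligible.
\item Up to a negligible term, $((H-E)u)_\rho$ is microlocalized in an arbitrarily small neighbourhood of $\cC$.
\end{enumerate}
\end{cond}

For fixed $f\in L^{2,\infty}$, the family $u=R(E+\i0)f$ with $\rho_*=1$ satisfies Condition \ref{cond:out}. Only (2) needs an argument. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $[0,1]$. Replacing $f$ by $\chi(H)f$ changes $u$ by a rapidly decaying function. All commutators of $H$ with $A$ are combinations of $T$ and $V$, so $A^NR(\i)^N$ preserves $L^{2,\infty}$. Hence $r\chi(H)f$ lies in the domain of every $A^N$. Now \eqref{eq:A1} gives $\|1(A\leq-a)r^{-1}u\|=O(a^{-\infty})$, and this implies (2).

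Under Condition \ref{cond:out} we have $e\geq0$ on $\cW$, and $\cW\setminus\cC$ is invariant under the flow as long as no collision occurs.

\subsection{Location of the wave front set}

\begin{prop}\label{prop:rad}
Under Condition \ref{cond:out}, $\nu\geq(k_*+2e)^{1/2}$ on $\Wr$.
\end{prop}

\begin{proof}
Suppose that $(\nu_1,e_1)\in\Wr$ and $\nu_1<(k_1+2e_1)^{1/2}$, where $0<k_1<k_*$. Choose a smooth non-decreasing $g\geq0$ with $g(e_1)=0$ and $g(e)=e$ for large $e$, and put
\[
\Psi=\nu-(k_1+2e)^{1/2}+g(e).
\]
Since $\nu\geq0$ on $\Wr$, this function attains a negative minimum $\Psi_0$ on $\Wr$, say at $(\nu_0,e_0)$. By \eqref{eq:red}, near that point and for $e\geq0$,
\begin{equation}\label{eq:Psi}
\Psi'=\tfrac12\eta^2+e\big(1-\nu(k_1+2e)^{-1/2}+\nu\,\partial_eg\big)\geq\tfrac12\eta^2 .
\end{equation}
We shall show that $(\nu_0,e_0)\notin\Wr$.

\noindent{\bf Step I}. No point of $\cW$ over $(\nu_0,e_0)$ has $\eta=0$. Indeed, a short backward orbit from such a point lies in $\cW$. By minimality and \eqref{eq:Psi}, $\eta$ vanishes on it. This contradicts \eqref{eq:cc}, since $\nu_0^2-2e_0<k_1$.

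\noindent{\bf Step II}. Put $P=r^{1/2}(H_h-E\rho)r^{1/2}$. In the variable $y=2r^{1/2}$, whose dual variable is $\nu$, this operator is unitarily equivalent to
\[
-\tfrac12h^2\partial_y^2+\frac{h^2(-\Delta_{S^5}+{\rm const})}{2r}+V(\hat x)-E\rho\,r .
\]
The singular term $V(\hat x)$ commutes with all radial operators.

Let $a(r,\nu)$ be supported near $(1,\nu_0)$, and let $E\rho$ be near $e_0$. Put $w=\Op_h(a)r^{-1/2}u_\rho$ and $N(a)=\|w\|^2+\|h\nabla_{S^5}w\|^2$. The source is negligible here. We claim that
\begin{equation}\label{eq:coerc}
\|w\|^2\leq C_0\|h\nabla_{S^5}w\|^2+ChN(\tilde a)+O(h^\infty),
\end{equation}
with $C_0$ independent of $a$.

Take a partition $\chi_1^2+\chi_2^2=1$ on $S^5$ such that $|V|\geq M$ on $\supp\chi_1$ and $\chi_2=0$ near the collisions. Only the commutator of $P$ with $\Op_h(a)$ contributes to $Pw$. Pairing $Pw$ with $\operatorname{sgn}(V)\chi_1^2w$ we obtain
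\[
M\|\chi_1w\|^2\leq C_1N(a)+ChN(\tilde a)+O(h^\infty),
\]
with $C_1$ independent of $M$ and $a$. We fix $M=2C_1$. By Step I, if $\supp a$ is small enough, the wave front set of $\chi_2w$ keeps a fixed distance from $\{\eta=0\}$. So $\|\chi_2w\|\leq C\|h\nabla_{S^5}(\chi_2w)\|+O(h^\infty)$. These two bounds give \eqref{eq:coerc}.

\noindent{\bf Step III}. Let $\delta>0$ be small, and consider the radial symbol
\[
b=F\big(\Psi+(\ln r)^2\big)\chi(\Psi),\qquad\text{with }e=E\rho\,r .
\]
Here $F=0$ on $[\Psi_0+\delta,\infty[$ and $F'=-F_1^2$, where $F_1$ is smooth and positive on $]-\infty,\Psi_0+\delta[$. The function $\chi$ rises from $0$ to $1$ on $[\Psi_0-2\delta,\Psi_0-\delta]$. On $\supp b$ we have $|\ln r|\leq\sqrt{3\delta}$.

The expectation of $\frac\i h[P,\Op_h(b)]$ in $r^{-1/2}u_\rho$ is negligible. So are the terms containing derivatives of $\chi$, by the minimality of $\Psi_0$ (for angular derivatives, interpolate with Condition \ref{cond:out} (1)). Put $a=F_1(\Psi+(\ln r)^2)\chi(\Psi)^{1/2}$, where we take $\chi^{1/2}$ smooth. By \eqref{eq:Psi} the remaining terms give
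\[
\|h\nabla_{S^5}w\|^2\leq C_2\sqrt\delta\,\|w\|^2+ChN(\tilde a)+O(h^\infty),
\]
with $C_2$ independent of $\delta$. For small $\delta$, this and \eqref{eq:coerc} yield $N(a)\leq ChN(\tilde a)+O(h^\infty)$. Iteration, with slightly decreasing values of $\delta$, shows that $(\nu_0,e_0)\notin\Wr$.
\end{proof}

Next we convert this into information on the outer electron when the inner one is close to the nucleus. A symbol $b(r_1,\p_1)$ is quantized in the variable $r_1$ alone.

\begin{lemma}\label{lem:coll}
Assume Condition \ref{cond:out}. Let $\gamma'<k_*$, and restrict $E\rho$ to a bounded set and $r_1$ to a compact subset of $]0,\infty[$. There is $\delta>0$ such that $\Op_h(b)u_\rho$ is negligible in $\{r_2<\delta\}$ whenever $b(r_1,\p_1)$ has order zero and $\p_1\leq(2E\rho+\gamma'/r_1)^{1/2}$ on $\supp b$. Moreover, $u_\rho$ is negligible near $\{x_1=x_2\}$.
\end{lemma}

\begin{proof}
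Near $x_1=x_2$ we have $V-E\rho\geq1$. The last assertion thus follows from the energy identity and iteration.

For the first one we use the variables $\ln r_1,\ln r_2$. Their dual variables $a_j=r_j\p_j$ are the symbols of $hA_j$. If $w$ is supported in $\{r_2\leq3\delta\}$, with $r_1$ in a compact set, then
\[
\Re\langle r_2^2w,(H_h-E\rho)w\rangle\geq\tfrac12\|hr_2\nabla w\|^2-C(\delta+h^2)\|w\|^2,
\qquad\|hr_2\nabla w\|\geq\|hA_2w\| .
\]
Take $w=\chi\,\theta(hA_2)\chi u_\rho$, where $\chi$ is a cutoff in $(r_1,r_2)$ and $\theta$ vanishes on $\{|a_2|\leq C_1\sqrt\delta\}$. If $C_1$ is large, the left side controls $N=\|w\|^2+\|hr_2\nabla w\|^2$ up to $Ch\tilde N+O(h^\infty)$. Here $\tilde N$ is defined with larger cutoffs.

The operator $r_2^2(H_h-E\rho)$ is a sum of products of at most two components of $hr_2\nabla$. Its coefficients are bounded, with all derivatives in $\ln r_1,\ln r_2$. Commuting it with the cutoffs therefore bounds the left side by $Ch\tilde N+O(h^\infty)$. By iteration, $u_\rho$ is negligible where $r_2\leq2\delta$ and $|a_2|\geq2C_1\sqrt\delta$.

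On the rest of $\supp b\cap\{r_2\leq2\delta\}$ we have, for small $\delta$,
\[
\nu=r^{-1/2}(a_1+a_2)\leq(k_1+2E\rho\,r)^{1/2}\quad\text{for some }k_1<k_* .
\]
There $u_\rho$ is negligible by Proposition \ref{prop:rad} and Condition \ref{cond:out} (2). Note that the radial operators $\chi(r)\theta(hA_1+hA_2)$ belong to the calculus in $\ln r_1,\ln r_2$, so the two statements can be combined by a partition of unity.
\end{proof}

\begin{prop}\label{prop:wf}
Under Condition \ref{cond:out}, $\cW\subseteq\cU\cup\cS$. Near $\cC$ the set $\cW$ is contained in the local unstable manifold.
\end{prop}

\begin{proof}
Follow a point of $\cW\setminus\cS$ backwards. The orbit stays in $\cW$, and by Lemma \ref{lem:S} it stays outside $\cS$. On it $\nu\geq\nu_*$, so $e$ is bounded. Lemma \ref{lem:coll} with $\gamma<\gamma'<k_*$ shows that $\hat x$ stays away from the collisions. Hence the orbit is relatively compact in the reduced space. By \eqref{eq:red}, $\nu$ is monotone on it, so $e=0$ and $\eta=0$ on its limit set. By \eqref{eq:cc} it tends to $\cC$, and thus it lies in $\cU$.

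The closure of $\cS$ does not meet $\cC$. An orbit of $\cU\cap\{e\geq0\}$ that has left a neighbourhood of $\cC$ cannot return close to $\cC$, since $\nu$ has increased. This gives the second assertion.
\end{proof}

\section{The flux along the unstable manifold}\label{sec:flux}

In Subsections \ref{ss:conc}--\ref{ss:trans} we consider $u=R(E+\i0)f$ for a fixed $f\in L^{2,\infty}$. All estimates are uniform in $E\in[0,1]$.

\subsection{Symbols and flux}

We fix a small $\epsilon>0$ and put
\[
\beta=10\epsilon,\qquad l=\tfrac14-4\epsilon,\qquad l_1=\tfrac14-2\epsilon,\qquad\lambda=\zeta+l .
\]
We require $3\beta<\min(\beta_0,\frac18)$.

We use symbols supported near $\cC$ in a shell $r\asymp\rho$, for which each derivative in $\ln r$ or in the reduced variables costs at most a factor $\rho^{1/4-\epsilon}$. After the scaling \eqref{eq:scale} this is the class $S_\delta$ of \cite{Zw} with $\delta=\frac12-2\epsilon$. Each step of its calculus gains $\rho^{-2\epsilon}$.

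We say that $u$ has \emph{mass} $O(M(\rho))$ in a region if
\[
\rho^{-3/2}\|\Op(a)u\|^2=O(M(\rho))
\]
for all bounded symbols $a$ of this class supported in the region. It is negligible there if the mass is $O(\rho^{-\infty})$.

Let $\theta$ be a smooth function that rises from $0$ to $1$ in a short interval around $1$. The \emph{flux} of $a$ at radius $\rho$ is
\[
\Phi_\rho(a)=\Phi_\rho(a;u)=\big\langle u,\Op\big(a\,\{\Hc,\theta(r/\rho)\}\big)u\big\rangle .
\]
Suppose that $a$ is bounded and that $u$ has mass $O(M)$ near $\supp a$. The expectation in $u$ of the commutator of $H$ with $\Op(a\,r\partial_r\theta(r/\rho))$ is negligible. This and the sharp G\aa rding inequality give
\begin{subequations}\label{eq:flux}
\begin{align}
\rho\partial_\rho\Phi_\rho(a)&=\Phi_\rho(Da)+O(\rho^{-2\epsilon}M),\label{eq:flux1}\\
\Phi_\rho(a)&\geq-C\rho^{-2\epsilon}M\quad\text{if }a\geq0 .\label{eq:flux2}
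\end{align}
\end{subequations}
Negligible terms are omitted here and below. Conversely, the fluxes of $a\geq0$ at nearby radii bound the mass in $\{a\geq c\}$, for any $c>0$, up to the same error. Inequalities between symbols need only hold where $u$ is not negligible.

\subsection{Concentration near $\cU$}\label{ss:conc}

Put $n=(s^2+J^2)^{1/2}$.

\begin{lemma}\label{lem:conc}
In a fixed neighbourhood of $\cC$, the function $u$ is negligible outside the set
\begin{equation}\label{eq:G}
\phi\leq r^{-5\beta},\qquad n\leq r^{-\beta}|q|+r^{-l_1},\qquad|e-Er|\leq r^{-l_1}.
\end{equation}
\end{lemma}

\begin{proof}
The last restriction follows from ellipticity.

\noindent{\bf Step I}. Let $w\geq1$ be a polynomially bounded function, which is a symbol of our class with weight $w$. Suppose that $|Dw|\leq Cw$ and
\begin{equation}\label{eq:w}
Dw\leq C-cw,\qquad c>0,
\end{equation}
wherever $u$ is not already known to be negligible. We claim that $u$ is negligible in $\{w\geq r^\delta\}$ for every $\delta>0$.

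Let $\chi$ be a product of non-increasing cutoffs in $\phi$, $q^2$ and $e^2$. By Proposition \ref{prop:wf} we may discard the derivatives of the first factor. The other two have $D\chi\leq0$ near $\cU$. Hence, for large $N$,
\[
D(w^N\chi)\leq-w^N\chi+C_N\chi .
\]
The mass of $u$ is $O(\rho^{M_0})$ for some $M_0>0$. Suppose that its mass with the weight $w^N$ is $O(\rho^{M})$ near $\supp\chi$. Then \eqref{eq:flux} gives
\[
\rho\partial_\rho\Phi_\rho(w^N\chi)\leq-\Phi_\rho(w^N\chi)+C\rho^{M_0}+C\rho^{M-2\epsilon}.
\]
We integrate this and iterate, obtaining $\Phi_\rho(w^N\chi)=O(\rho^{M_0})$. Since $M_0$ does not depend on $N$, the claim follows.

\noindent{\bf Step II}. By Lemma \ref{lem:coord} (i), Step I applies to $w=1+r^{6\beta}\phi$. This gives the first restriction in \eqref{eq:G}. For $2\beta\leq m\leq\frac14-\epsilon$ we now put
\[
w_m=1+n^2/\Delta,\qquad\Delta=r^{-4\beta}q^2+r^{-2m}.
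\]
By Lemma \ref{lem:coord} (iii), in a small neighbourhood of $\cC$,
\[
Dn^2\leq-\tfrac9{10}n^2+C\phi q^2,\qquad
D\Delta\geq-\big(\tfrac12+Cr^{-2\beta}w_m^{1/2}\big)\Delta .
\]
So the hypotheses of Step I hold for large $r$ where $\phi\leq r^{-5\beta}$ and $w_m\leq r^{3\beta}$.

Since $n^2\leq C\phi$, the function $w_{2\beta}$ is bounded where $\phi\leq r^{-5\beta}$. If $u$ is negligible in $\{w_m\geq r^\beta\}$ and $m\leq m'\leq m+\beta$, then it is negligible in $\{w_{m'}\geq r^{3\beta}\}$, and Step I applies to $w_{m'}$. After finitely many steps we reach $m=\frac14-\epsilon$. This gives the second restriction.
\end{proof}

From now on all symbols are tacitly multiplied by a cutoff of our class that equals $1$ on the set \eqref{eq:G}, and is supported in the same set with larger constants. Terms containing derivatives of this cutoff are negligible.

\subsection{The density on Wannier's orbit}

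We examine $u$ in a window around $q=0$ that is slightly wider than the scale $r^{-1/4}$ set by the uncertainty principle. Put
\[
Q=r^{l}q,\qquad S=r^{1/2-l}s,\qquad\rho_0=E^{-\zeta/\lambda},
\]
where $\rho_0=\infty$ for $E=0$. A \emph{window} is a region $\{|Q|\leq C,\ r\leq C\rho_0\}$. In a window $Er\leq Cr^{-l/\zeta}$. On its intersection with \eqref{eq:G}, the distance to $\cC$ is therefore $O(r^{-\beta})$, and $n=O(r^{-l_1})$. There Lemma \ref{lem:coord} (iii) and (iv) give, in the sense of our symbol class,
\begin{equation}\label{eq:QS}
DQ=\lambda Q+O(r^{-2\epsilon}),\quad DS=-\lambda S+O(r^{-2\epsilon}),\quad\{S,Q\}=1+O(r^{-2\epsilon}).
\end{equation}
For the second formula note that $\frac12-2l-\beta=-2\epsilon$.

\begin{prop}\label{prop:window}
In every window $u$ has mass $O(\rho^{-\lambda})$. For $\chi\in C_c^\infty(\R)$ and $\rho\leq C\rho_0$,
\begin{equation}\label{eq:cauchy}
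\rho\partial_\rho\Phi_\rho\big(r^\lambda\chi(Q)\big)=O(\rho^{-\epsilon}).
\end{equation}
If $\psi(Q,r/\rho)$ is smooth and compactly supported in $Q$, then
\begin{equation}\label{eq:equi}
\Phi_\rho(r^\lambda\partial_Q\psi)=O(\rho^{-\epsilon}).
\end{equation}
\end{prop}

\begin{proof}
Assume that $u$ has mass $O(\rho^{-\kappa})$ in every window, where $\kappa\leq\lambda$. This is true for some $\kappa$.

\noindent{\bf Step I}. Let $v=\Op(S)u$, where $S$ is cut off to a fixed neighbourhood of $\cC$. We show that $v$ has mass $O(\rho^{-\kappa-2\epsilon})$ in every window.

Put $\Omega=\{\Hc,\ln r\}=\nu r^{-3/2}$. The operators $\Op(\Omega S)$ and $\Op(\Omega)\Op(S)$ differ by a term of order $r^{-3/2-l}$. By \eqref{eq:QS} we thus have, microlocally in a window,
\[
(H-E)v=\i\lambda\Op(\Omega)v+\Op\big(O(r^{-3/2-2\epsilon})\big)u .
\]
Suppose that $v$ has mass $O(\rho^{-\kappa'})$ in every window. Let $\chi\geq0$ and $Q\chi'(Q)\leq0$. When we repeat the derivation of \eqref{eq:flux1} for $v$, the first term on the right contributes $-2\lambda\Phi_\rho(\chi(Q);v)$. Since $D\chi(Q)\leq Cr^{-2\epsilon}$, we obtain
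\[
\rho\partial_\rho\Phi_\rho(\chi(Q);v)\leq-2\lambda\,\Phi_\rho(\chi(Q);v)+C\rho^{-2\epsilon}(\rho^{-\kappa'}+\rho^{-\kappa}).
\]
As $\kappa+2\epsilon<2\lambda$, integration allows us to replace $\kappa'$ by $\min(\kappa',\kappa)+2\epsilon$. Finitely many repetitions prove the assertion.

\noindent{\bf Step II}. Let $B=\Op(\psi\,\{\Hc,\theta(r/\rho)\})$. By the third formula in \eqref{eq:QS},
\[
\Phi_\rho(\partial_Q\psi)=\langle u,\i[\Op(S),B]u\rangle+O(\rho^{-\kappa-2\epsilon}).
\]
For real $\psi$ the commutator term is at most $2|\langle v,Bu\rangle|$. By Step I and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dQ}
\Phi_\rho(\partial_Q\psi)=O(\rho^{-\kappa-\epsilon}).
\end{equation}

\noindent{\bf Step III}. We have
$D(r^\lambda\chi(Q))=\lambda r^\lambda\partial_Q(Q\chi)+O(r^{\lambda-2\epsilon})$.
So \eqref{eq:flux1} and \eqref{eq:dQ} give
\[
\rho\partial_\rho\Phi_\rho\big(r^\lambda\chi(Q)\big)=O(\rho^{\lambda-\kappa-\epsilon}).
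\]
Integrating, we may replace $\kappa$ by $\min(\lambda,\kappa+\epsilon/2)$. After finitely many steps $\kappa=\lambda$. The last two displays then become \eqref{eq:equi} and \eqref{eq:cauchy}.
\end{proof}

For $E=0$, Proposition \ref{prop:window} shows that there is a number $c_0(f)\geq0$ such that
\begin{equation}\label{eq:c0}
\lim_{\rho\to\infty}\Phi_\rho\big(r^\lambda\chi(Q);R(0+\i0)f\big)=c_0(f)\int\chi(Q)\,\d Q .
\end{equation}
Indeed, the limit exists by \eqref{eq:cauchy}, and by \eqref{eq:equi} it vanishes if $\int\chi=0$. It is a pointwise limit of continuous quadratic forms on the Fr\'echet space $L^{2,\infty}$. By the uniform boundedness principle, $c_0$ is a continuous quadratic form.

\subsection{Transport to the scale $1/E$}\label{ss:trans}

For $E>0$ we extend the label to a neighbourhood of $\cC$ by $\tau=(Er)^{-\zeta}q$. We fix $e_1>0$ so small that the part of $\cU$ where $|\tau|\leq\tau_*+2$ and $0<e\leq4e_1$ lies well inside the neighbourhood used above.

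\begin{prop}\label{prop:flux}
For $r\asymp e_1/E$ with $Er\leq3e_1$, the mass of $u$ in $\{|\tau|\leq\tau_*+1\}$ is $O(E^\zeta)$. For $\chi\in C_c^\infty(]-\tau_*-1,\tau_*+1[)$,
\[
\Phi_{e_1/E}(\chi(\tau))=E^\zeta\Big(c_0(f)\int\chi(\tau)\,\d\tau+o(1)\Big)\quad\text{as }E\searrow0 .
\]
\end{prop}

\begin{proof}
For fixed $\rho$, the flux $\Phi_\rho(r^\lambda\chi(Q))$ is continuous at $E=0$ by Proposition \ref{prop:res}. The bound \eqref{eq:cauchy} is uniform in $E$. Hence
$\Phi_{\rho_0}(r^\lambda\chi(Q))\to c_0(f)\int\chi$.

We have $\tau=(\rho_0/r)^\lambda Q$ and $\rho_0^\lambda=E^{-\zeta}$. So $E^{-\zeta}\chi(\tau)-r^\lambda\chi(Q)$ has integral zero in $Q$. By \eqref{eq:equi} the asserted asymptotics hold at the radius $\rho_0$ in place of $e_1/E$. The mass bound at that radius is part of Proposition \ref{prop:window}.

For $r\geq\rho_0/2$ we have $(Er)^{-\zeta}\leq Cr^l$. Thus $\chi(\tau)$ belongs to our symbol class. By Lemma \ref{lem:coord} (iii) and \eqref{eq:G}, $D\tau=O(r^{-2\epsilon})$ for bounded $\tau$. Let $M$ bound the mass in a slightly larger region, at all radii from $\rho_0$ up to $\rho\leq3e_1/E$. Then \eqref{eq:flux1} gives
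\[
|\Phi_\rho(\chi(\tau))-\Phi_{\rho_0}(\chi(\tau))|\leq C\rho_0^{-2\epsilon}M+O(E^\infty).
\]
Since $\rho_0^{-1}$ is a positive power of $E$, iteration gives $M=O(E^\zeta)$. The right side is then $o(E^\zeta)$.
\end{proof}

\subsection{The coefficient does not vanish identically}

\begin{prop}\label{prop:nonzero}
There is $f\in C_c^\infty(\R^6)$ with $c_0(f)>0$.
\end{prop}

\begin{proof}
Let $E=0$, and let $\rho_*$ be a large parameter.

\noindent{\bf Step I}. On the sphere $r=\rho_*$ we prescribe the phase and the amplitude
\[
\tfrac14\nu_*\zeta\rho_*^{1/2}q_0^2,\qquad\chi_0\big(\rho_*^{3\beta}|x_1+x_2|/r\big).
\]
Here $\chi_0\in C_c^\infty(\R)$ equals $1$ near $0$. We solve the eikonal equation, with positive radial derivative, and the transport equations. This yields an outgoing WKB solution $w$ of $Hw=O(\rho_*^{-\infty})$ in a shell $|r/\rho_*-1|<\delta$, where $\delta>0$ is small and independent of $\rho_*$. The expansion is asymptotic because $6\beta<\frac12$.

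The data are invariant under rotations and under exchange of the electrons. So on the associated Lagrangian manifold we have $J=0$, and $s=0$ where $r_1=r_2$. The initial phase was chosen so that $Dq_0=\zeta q_0$ to first order at $\cC$. This means that the Lagrangian manifold is tangent there to the unstable direction, and the linearized flow preserves this property. Consequently, over $\supp w$,
\[
\phi=O(\rho_*^{-6\beta}),\qquad s=O(\rho_*^{-3\beta}|q|).
\]

It follows that the weights $1+r^{6\beta}\phi$ and $w_m$ of Lemma \ref{lem:conc} are bounded on the microsupport of $w$. Moreover, in every window the norm of $\Op(S)w$ is smaller than that of $w$ by a factor
\[
O\big(\rho_*^{1/2-2l-3\beta}+\rho_*^{3\beta-l}\big)=O(\rho_*^{-\epsilon}).
\]
The first term comes from the values of $S$ on the Lagrangian manifold, and the second from derivatives of the amplitude.

We may assume that $\theta'$ is supported in $]1-\delta/4,1+\delta/4[$. Fix $\chi\geq0$ with $\int\chi=1$, and normalize $w$ by $\Phi_{\rho_*}(r^\lambda\chi(Q);w)=1$. The masses of $w$ and $\Op(S)w$ in windows are then $O(\rho_*^{-\lambda})$ and $O(\rho_*^{-\lambda-2\epsilon})$, respectively.

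\noindent{\bf Step II}. Let $\chi_1(r/\rho_*)$ rise from $0$ to $1$ inside $]1-\delta,1-\delta/2[$. Put $f=[H,\chi_1]w$ and $u=R(0+\i0)f$. The source $f$ is microlocalized at $\cC$, where the symbol of $A$ is $\nu_*r^{1/2}$. By Proposition \ref{prop:res} the family of these $u$ satisfies Condition \ref{cond:out}, and
\[
\big\|1\big(A\leq\tfrac9{10}\nu_*\rho_*^{1/2}\big)r^{-1}u\big\|=O(\rho_*^{-\infty}).
\]
Thus $u$ is negligible near $\cC$ at $r=\rho_*/2$. By propagation, $u-w$ is negligible near $\cC$ for $|r/\rho_*-1|\leq\delta/3$.

\noindent{\bf Step III}. Proposition \ref{prop:wf} applies to this family. The proofs of Lemma \ref{lem:conc} and Proposition \ref{prop:window} only integrate differential inequalities towards larger radii. We can start them at $\rho_*$, where Steps I and II supply the initial bounds, uniformly in $\rho_*$. So \eqref{eq:cauchy} holds for $\rho\geq\rho_*$ with a constant independent of $\rho_*$. It follows that $c_0(f)=1+O(\rho_*^{-\epsilon})$.
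\end{proof}

\section{Propagation into the channels}\label{sec:ch}

In this section we use the scaling \eqref{eq:scale} with $\rho=1/E$. Thus $h=\sqrt E$, and the energy is $1$.

Let $\Pi'$ be a projection commuting with $H_h$. By \eqref{eq:A2}, the spectral measure of $H_h$ on $\Ran\Pi'$ has, at almost every positive energy, a density acting from $L^{2,1}$ to $L^{2,-1}$. We denote its quadratic form at the energy considered by $\|g\|_{\Pi'}^2$. We have $\|g\|_{\Pi'}^2\leq\|g\|_I^2=\pi^{-1}\Im\langle g,(H_h-1-\i0)^{-1}g\rangle$. A dyadic decomposition in \eqref{eq:A2} gives
\begin{equation}\label{eq:nontrap}
\|g\|_I\leq Ch^{-1/2}\|\langle hA\rangle g\|,\qquad\|g\|_I\leq Ch^{-C}\|\langle x\rangle g\|_{H^{-2}} .
\end{equation}
The second bound follows from the first by inserting a power of $(H_h-\i)^{-1}$. These seminorms vanish on $(H_h-1)w$ for rapidly decaying $w\in H^2$. They are invariant under $\e^{-\i t(H_h-1)/h}$.

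We estimate them by Kato's smoothness theorem \cite{Ka}. Let $\mathcal I$ be an interval, let $B$ be bounded, and put $\psi(t)=\e^{-\i tH_h/h}\psi$. If
\begin{equation}\label{eq:kato}
\int_\R\|B^*\psi(t)\|^2\d t\leq2\pi hM^2\|\psi\|^2\quad\text{for all }\psi\in\Ran\Pi'1_{\mathcal I}(H_h),
\end{equation}
then $\|Bg\|_{\Pi'}\leq M\|g\|$ at almost all energies in $\mathcal I$, and conversely. We apply this with a fixed interval $\mathcal I$ around $1$, first for rational $h$. Since our operators $B$ depend continuously on $h$, the conclusions hold with $h=\sqrt E$ for almost all $E$.

\subsection{Single ionization}

Fix a smooth function $\chi=\chi(r_2/r_1)$ that equals $1$ near $\{r_2\leq c_1r_1\}$ and vanishes near $\{r_2\geq r_1\}$.

\begin{lemma}\label{lem:single}
Let $b(r_1,\p_1)$ have order zero. Suppose that on its support $r_1$ stays in a compact subset of $]0,\infty[$ and $\p_1\geq(2+\gamma'/r_1)^{1/2}$, where $\gamma'>\gamma$. Then
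\[
\|\chi\Op_h(b)g\|_\Pi=O(h^\infty)\|g\| .
\]
\end{lemma}

\begin{proof}
Choose $\delta>0$ so small that $\p_1-\kappa(r_1)$ has a positive lower bound on $\supp b$, where $\kappa(r_1)=(2+4\delta+\gamma/r_1)^{1/2}$. Let $\mathcal I=[1-\delta,1+\delta]$ and $\psi\in\Ran\Pi1_{\mathcal I}(H_h)$ with $\|\psi\|=1$. Consider
\[
G=\chi\Op_h(a)\chi,\qquad a=F_1(r_1)F_2\big(\p_1-\kappa(r_1)\big).
\]
Each $F_j$ is a symbol of order zero that vanishes to the left of a small positive number. To the right of that number $F_j'>0$, and $F_j'(y)=y^{-2}$ for large $y$. We work in the calculus in $(r_1,\p_1)$, which gains $h\langle r_1\rangle^{-1}\langle\p_1\rangle^{-1}$ at each step.

As $t\to+\infty$, $\psi(t)$ is asymptotic to a Dollard evolution with $|\xi|^2\leq2+2\delta$. Hence $\langle G\rangle_{\psi(t)}\to0$. As $t\to-\infty$ the state leaves every compact set, so $\liminf\langle G\rangle_{\psi(t)}\geq0$ by the G\aa rding inequality. Thus the integral over $t\in\R$ of $\langle\frac\i h[H_h,G]\rangle_{\psi(t)}$ is non-positive.

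First consider the terms containing derivatives of $\chi$. By Plancherel's theorem their time integrals are energy integrals of the same forms, evaluated on exact generalized eigenfunctions with energies $E'\in\mathcal I$. Near $\supp\nabla\chi$ the potential is a symbol of order $-1$. By \eqref{eq:barrier} we have $\frac12\p_1^2+V-E'\geq c\langle\p_1\rangle^2$ there on $\supp a$, and the remaining kinetic energy is non-negative. The energy identity therefore gains a factor $h/r_1$ in the localized $H^1$-norm at each iteration. By \eqref{eq:nontrap} these terms contribute $O(h^\infty)$.

The Hamiltonian of the inner electron commutes with $\Op_h(a)$. The rest of the commutator is thus $\chi(\Op_h(a_0)+L_1^2\Op_h(a_1))\chi$, up to terms of lower order. Here $L_1=x_1\times hp_1$ commutes with the calculus, and
\[
a_0=\p_1F_1'F_2+F_1F_2'\Big(\frac{\gamma\p_1}{2\kappa r_1^2}-\frac Z{r_1^2}-\partial_{r_1}\frac1{r_{12}}\Big),\qquad
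a_1=r_1^{-3}F_1F_2' .
\]
The bracket is non-negative on $\supp a\cap\supp\chi$.

Let $b_1$ be a symbol of order zero supported where both arguments of the $F_j$ exceed their lower limits by a fixed amount. Define
\[
N(b_1)=\int_\R\Big(\big\|\Op_h\big(r_1^{-1}\langle\p_1\rangle^{1/2}b_1\big)\chi\psi(t)\big\|^2
+\big\|\Op_h\big(r_1^{-3/2}\langle\p_1\rangle^{-1}b_1\big)L_1\chi\psi(t)\big\|^2\Big)\d t .
\]
By \eqref{eq:nontrap} and \eqref{eq:kato} this is bounded by a power of $h^{-1}$. The sharp G\aa rding inequality, with $x_1/r_1$ and $x_2$ as parameters, now gives $N(b_1)\leq ChN(\tilde b_1)+O(h^\infty)$, where $\tilde b_1=1$ near $\supp a$. By iteration $N(b)=O(h^\infty)$, and \eqref{eq:kato} completes the proof.
\end{proof}

\subsection{Double ionization}

\begin{lemma}\label{lem:double}
Let $z$ be a point of energy $1$ whose forward orbit has no collision and has an asymptotic velocity $v=(v_1,v_2)$ with $v_1,v_2,v_1-v_2\neq0$. Let $\mathcal O\subseteq S^5$ be a neighbourhood of $v/|v|$, and put $\Pi'=I-1_{\mathcal O}(\hat v^+)\Pi$. If $b\in C_c^\infty$ is supported close to $z$, then
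\[
\|\Op_h(b)g\|_{\Pi'}\leq C\|g\| .
\]
\end{lemma}

Compared with \eqref{eq:nontrap}, this is a gain of $h^{1/2}$.

\begin{proof}
By Egorov's theorem we may move $z$ far along its orbit. Put $y=x\cdot v/|v|^2$ and
\[
a=F_0(y)\,F\big(\delta^{-2}(|\xi-v|^2+y^{-1})\big)\,F\big((K\delta)^{-2}|x/y-v|^2\big).
\]
Here $F$ is non-increasing, equals $1$ on $[0,1]$ and vanishes on $[2,\infty[$. The function $F_0$ rises from $0$ to $1$ around the large number $y(z)$, with $F_0'(y(z))>0$.

We take $K$ large and then $\delta$ small. On $\supp a$ the force is $O(y^{-2})$ and $\dot y=1+O(\delta)$. So $|\xi-v|^2+y^{-1}$ decreases along the flow. Moreover
\[
y\,\frac{\d}{\d t}(x/y-v)=-(x/y-v)+O(\delta),
\]
so $|x/y-v|$ decreases where it exceeds $K\delta$. Hence $\{\Hc,a\}\geq0$, with strict inequality at $z$. This bracket is a symbol of order $-1$ in $x$, compactly supported in $\xi$.

Let $\psi\in\Ran\Pi'1_{\mathcal I}(H_h)$. The support of $a$ lies in a narrow cone around $v$. By asymptotic completeness, $\langle\Op_h(a)\rangle_{\psi(t)}\to0$ as $t\to+\infty$. As before, the lower limit as $t\to-\infty$ is non-negative. The error in the sharp G\aa rding inequality is of order $h\langle x\rangle^{-2}$ and is localized to bounded $\xi$. Therefore
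\[
\int_\R\|\Op_h(b)^*\psi(t)\|^2\d t\leq Ch\int_\R\|\langle hA\rangle^{-1}\psi(t)\|^2\d t+O(h^\infty)\|\psi\|^2\leq Ch\|\psi\|^2,
\]
where we used \eqref{eq:nontrap}. Now apply \eqref{eq:kato}.
\end{proof}

\section{End of the proof of Theorems \ref{thm:main} and \ref{thm:share}}\label{sec:end}

Let $u=R(E+\i0)f$. We write the formulas in the original variables, in which $\sigma_f(E)=\|f\|_\Pi^2$. Microlocal statements refer to the scale $\rho=1/E$. We may assume that $\theta^{1/2}$ is smooth, and we put
\[
\chi_1=\theta(Er/e_1)^{1/2},\qquad\chi_2=\theta(Er/2e_1)^{1/2}.
\]

For real $\chi\in C_c^\infty(]-\tau_*-1,\tau_*+1[)$ we define a symbol $b_\chi$. On the sphere $Er=e_1$ it equals $\chi(\tau)$ times a fixed cutoff to a small neighbourhood of $\cU$. It is constant along the flow for $e_1/2\leq Er\leq\frac52e_1$, and is cut off outside this shell. Put
\[
w_\chi=\Op(b_\chi)u,\qquad g_\chi=[H,\chi_1]w_\chi .
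\]

\noindent{\bf Step I}. If $\chi=1$ near $[-\tau_*,\tau_*]$, then
\begin{equation}\label{eq:step1}
\|f-g_\chi\|_\Pi=O(E^\infty).
\end{equation}
Indeed, $(H-E)((1-\chi_1)u)=(1-\chi_1)f-[H,\chi_1]u$, and $\chi_1f=O(E^\infty)$. So it suffices to estimate $g=[H,\chi_1](u-w_\chi)$. This function is polynomially bounded and supported in a shell.

By Lemma \ref{lem:coll}, $g$ is negligible near $x_1=x_2$. Near $x_2=0$ it has, up to a negligible term, the form treated in Lemma \ref{lem:single}. The same holds near $x_1=0$, with the electrons exchanged.

By Proposition \ref{prop:wf}, the rest of $g$ is microlocalized in a compact set of points that lie in $\cS$ or on orbits of $\cU$ with $|\tau|>\tau_*$. By Lemma \ref{lem:S}, each such point reaches $\cS$ in finite time without a collision. We use a finite partition of unity, Egorov's theorem and the invariance of the seminorm under the evolution. Then Lemma \ref{lem:single} applies again, and \eqref{eq:step1} follows.

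\noindent{\bf Step II}. For every $\chi$,
\begin{equation}\label{eq:step2}
\|g_\chi\|_I^2=\frac{E^\zeta}{2\pi}\Big(c_0(f)\int\chi^2\,\d\tau+o(1)\Big).
\end{equation}
To see this, apply $R(E+\i0)$ to $(H-E)((\chi_1-\chi_2)w_\chi)$. This gives
\[
R(E+\i0)g_\chi=(\chi_1-\chi_2)w_\chi+R(E+\i0)[H,\chi_2]w_\chi-R(E+\i0)(\chi_1-\chi_2)(H-E)w_\chi .
\]
We pair this with $g_\chi$.

The symbol of $A$ is close to $\nu_*r^{1/2}$. It is thus strictly larger on the microsupport of $[H,\chi_2]w_\chi$ than on that of $g_\chi$. By \eqref{eq:A2}, the second term contributes $O(E^\infty)$.

Since $b_\chi$ is constant along the flow, the principal symbol of $[H,\Op(b_\chi)]$ vanishes on $\supp(\chi_1-\chi_2)$. By \eqref{eq:A2} and the mass bound of Proposition \ref{prop:flux}, the third term contributes $O(hE^\zeta)$.

The first term gives
\[
\Im\langle[H,\chi_1]w_\chi,\chi_1w_\chi\rangle=\tfrac12\langle w_\chi,\i[H,\chi_1^2]w_\chi\rangle=\tfrac12\Phi_{e_1/E}(\chi(\tau)^2)+o(E^\zeta),
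\]
because $b_\chi=\chi(\tau)$ on the wave front set. Proposition \ref{prop:flux} now yields \eqref{eq:step2}.

\noindent{\bf Step III}. Let $\mathcal O\subseteq S^5$ be open and rotation invariant, and put
\[
\Pi_{\mathcal O}=1_{\mathcal O}(\hat v^+)\Pi,\qquad
\mathcal J=\{\tau\in\,]-\tau_*,\tau_*[\ \mid\hat v(\tau)\in\mathcal O\}.
\]
Suppose that $\hat v(\tau)\in\partial\mathcal O$ only for a null set of $\tau$. Given $\delta>0$, we can write a function $\chi$ as in Step I in the form $\chi=\chi^{\rm in}+\chi^{\rm out}+\chi^{\rm rem}$, where
\begin{itemize}
\item $\chi^{\rm in}$ is supported in $\mathcal J$, and $\|\chi^{\rm in}-1_{\mathcal J}\|_{L^2}\leq\delta$;
\item $\chi^{\rm out}$ is supported where $|\tau|<\tau_*$ and $\hat v(\tau)\notin\overline{\mathcal O}$;
\item $\|\chi^{\rm rem}\|_{L^2}\leq\delta$.
\end{itemize}
By Lemma \ref{lem:double} and the mass bound of Proposition \ref{prop:flux},
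\[
\|g_{\chi^{\rm in}}\|^2_{I-\Pi_{\mathcal O}}+\|g_{\chi^{\rm out}}\|^2_{\Pi_{\mathcal O}}=O(hE^\zeta).
\]
We combine this with \eqref{eq:step1} and \eqref{eq:step2}, and let first $E\searrow0$ and then $\delta\searrow0$. The result is
\begin{equation}\label{eq:final}
\lim_{E\searrow0}E^{-\zeta}\|f\|^2_{\Pi_{\mathcal O}}=\frac{c_0(f)}{2\pi}\,|\mathcal J| .
\end{equation}

For $\mathcal O=S^5$ this is Theorem \ref{thm:main}, with
\[
c(f)=\frac{\tau_*}{\pi}\,c_0(f).
\]
By Proposition \ref{prop:nonzero} this form is not identically zero.

If $F$ is real and as in Theorem \ref{thm:share}, then \eqref{eq:final} applies to $\mathcal O=\{F>t\}$ for all but countably many $t$. We approximate $F$ uniformly by finite linear combinations of the indicator functions of such sets. This proves Theorem \ref{thm:share}. \qed

\end{document}
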